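# On the High Temperature Limit for $Diff(S^1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [Pi2] Pickrell proposed to construct an analogue of Haar measure for $Diff(S^1)$ as the high temperature limit of the Malliavin–Shavgulidze measures, in the coordinates given by conformal welding. In this paper we prove that this limit exists, and we identify it. The welding curve collapses to a dendrite, the conformal embedding of the Brownian continuum random tree. We also find the rate of collapse, and show that the limit is singular with respect to each of its right translates by a $C^2$ diffeomorphism other than a rotation.

## §0. Introduction.

Let $\Delta$ be the unit disk and $\Delta^*$ the complementary disk about infinity. A quasisymmetric homeomorphism of $S^1$ has a unique factorization
$$\phi=l\circ diag\circ u.\tag{0.1}$$
Here $u=z(1+\sum_{n\ge1}u_nz^n)$ is univalent in $\Delta$, $l^{-1}=z+O(1)$ is univalent in $\Delta^*$, and $diag$ is multiplication by a number $\lambda$ with $0<|\lambda|\le1$. The maps $\lambda u$ and $l^{-1}$ uniformize the two sides of a quasicircle. This is the Virasoro analogue of the Birkhoff factorization of a loop. With the topology of convergence of coefficients, the triples $(l,\lambda,u)$ have a compact closure.

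For a loop group, the high temperature limit of Wiener measure in Birkhoff coordinates produces a biinvariant measure ([Pi1]). For $Diff(S^1)$ the role of Wiener measure is played by the Malliavin–Shavgulidze measure $\nu_\beta$. Let $b$ be a standard Brownian bridge on $[0,2\pi]$, viewed as a function on $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\vartheta$ be an independent uniform angle. Then $\nu_\beta$ is the law of
$$\phi_\beta(e^{it})=e^{i\Phi(t)},\qquad \Phi(t)=\vartheta+2\pi\,\frac{\int_0^te^{b/\sqrt\beta}}{\int_0^{2\pi}e^{b/\sqrt\beta}}.\tag{0.2}$$
In [Pi2] Pickrell embedded $\nu_\beta=\nu_{\beta,0,0}$ in a family $\nu_{\beta,c,h}$ weighted by Toeplitz determinants, and observed that there are limit points as $\beta\downarrow0$. He asked whether the limit exists, whether it is invariant, whether it is carried by quasisymmetric maps, and how $diag$ is distributed.

Much has been learned since. Airault and Malliavin axiomatized the invariance problem ([AM]). For $c\ge25$ the welding of the SLE loop has the desired transformation law ([BJ]; see also [FS]), but this measure is constructed by other means. The measures $\nu_\beta$ have reappeared as the basis of Schwarzian field theory. Bauerschmidt, Losev and Wildemann compute its partition functions and suggest studying its conformal welding ([BLW]), and Losev describes its local structure at high temperature ([Lo]). These works do not identify the limit of $\nu_\beta$ in the coordinates (0.1).

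We answer the four questions for $\nu_\beta$, the case which corresponds to Haar measure. For $s,t\in\mathbb T$ let $[s,t]$ and $[t,s]$ be the two arcs joining them, and set
$$d(s,t)=2\min\Big(\max_{[s,t]}b,\ \max_{[t,s]}b\Big)-b(s)-b(t).\tag{0.3}$$
The quotient of $\mathbb T$ by $\{d=0\}$ is Aldous' continuum random tree. Let $\tau$ be the point where $b$ is maximal, and let $(l_\beta,\lambda_\beta,u_\beta)$ be the factors of $\phi_\beta$.

**(0.4) Theorem.** *(a) Almost surely, as $\beta\downarrow0$, we have $\lambda_\beta\to0$, and $u_\beta$ converges uniformly on $\bar\Delta$, in the spherical metric, to a Hölder continuous map $u_*$ which is univalent in $\Delta$. The complement of $u_*(\Delta)$ is the dendrite $u_*(S^1)$, $u_*(e^{i\tau})=\infty$, and*
$$u_*(e^{is})=u_*(e^{it})\iff d(s,t)=0.$$

*(b) In the coordinates $(l,\lambda,u)$ the measures $\nu_\beta$ converge weakly, and*
$$\lim_{\beta\downarrow0}\nu_\beta=\mu^-\otimes\delta_0\otimes\mu^+.$$
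*Here $\mu^+$ is the law of $u_*$. The measure $\mu^-$ is obtained by welding a half-plane to $\Delta^*$ by means of a two-sided Bessel process of dimension three (see §3.3).*

*(c) If $\sigma$ is a $C^2$ orientation-preserving diffeomorphism of $S^1$ which is not a rotation, then $\mu^+$ and its right translate by $\sigma$ are mutually singular.*

*(d) The random variables $\log(|\lambda_\beta|/\beta)\big/\sqrt{\log(1/\beta)}$ are tight as $\beta\downarrow0$. In particular $|\lambda_\beta|=\beta^{1+o(1)}$ in probability.*

We do not treat the weighted measures with $(c,h)\neq(0,0)$.

The dendrite in (a) is a known object. Lin and Rohde ([LR], [Li]), following work of Barnes ([Ba]), proved that the relation $\{d=0\}$ has a unique conformal welding, that the complement is a Hölder domain, and that this welding is the limit of uniformly random Shabat trees. What is new in (a) is that it is the limit of the weldings of $\nu_\beta$. Our proof does not use their theorem. It does follow the outline of [AJKS] and [LR]: find many good scales around every point, deduce Hölder continuity, and conclude by removability.

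The main point is a construction of cutoff functions on the welded sphere. In a half-plane coordinate $y$ for $\Delta^*$, a Lipschitz cutoff in the variable $\sqrt\beta\log|y-y_0|$ has Dirichlet integral $O(\sqrt\beta)$. Seen from $\Delta$, the same functions converge in the Dirichlet norm to explicit functions on the tree. This reduces (a) to a one-dimensional estimate for Brownian paths.

The cutoff functions on the tree are defined in §1. In §2 we prove a deterministic convergence theorem. Parts (a) and (b) are proved in §3, and parts (c) and (d) in §4.

## §1. Trees and Classical Analysis.

The first two subsections collect known material. The third introduces the condition on $b$ under which we will prove convergence.

### §1.1. Notation.

We identify $S^1$ with $\mathbb T$. It is convenient to replace (0.1) by
$$f=g\circ\phi\ \text{ on }S^1,\qquad f=\frac1u+u_1,\qquad g=\frac{\lambda}{l^{-1}}+u_1.\tag{1.1.1}$$
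Then $f=1/z+O(z)$, so that $K=\hat{\mathbb C}\setminus f(\Delta)$ lies in $\{|w|\le2\}$. The map $g$ is a homeomorphism of $\bar\Delta^*$ onto $K$, conformal in $\Delta^*$, and $\partial K$ is a quasicircle. We have
$$u=\frac1{f-g(\infty)},\qquad|\lambda|\le4\,\mathrm{dist}(g(\infty),\partial K),\tag{1.1.2}$$
the inequality being Koebe's. By uniqueness of the welding, $f$ does not change when $\phi$ is replaced by $M\circ\phi$, $M\in PSU(1,1)$.

For a function $G$ on $\mathbb T$, let $[G]_\alpha$ be its Hölder seminorm, $Var(G)$ its total variation, and $\mathcal E(G)$ the Dirichlet integral of its harmonic extension. By Douglas' formula,
$$\mathcal E(G)\le C\int_0^\pi\Omega_G(\eta)\frac{d\eta}{\eta^2},\qquad\Omega_G(\eta)=\int_{\mathbb T}|G(t+\eta)-G(t)|^2dt.\tag{1.1.3}$$
Since $\int|G(t+\eta)-G(t)|dt\le\eta\,Var(G)$, we have
$$\Omega_G(\eta)\le\eta\,Var(G)\,\min([G]_\alpha\eta^\alpha,\ 2\sup|G|).\tag{1.1.4}$$
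Dominated convergence, applied to $G_j-G$, now gives the following.

**(1.1.5) Lemma.** *If $G_j\to G$ uniformly, and $Var(G_j)$ and $[G_j]_\alpha$ are bounded for some $\alpha>0$, then $\mathcal E(G_j)\to\mathcal E(G)<\infty$.*

### §1.2. Diameters, condensers and removability.

For $f$ as in (1.1.1) and an arc $I$,
$$\mathrm{diam}\,f(I)\ge4^{1-2\pi/|I|}.\tag{1.2.1}$$
Indeed, for $w\in f(I)$ the subharmonic function $\log|z(f-w)|$ vanishes at $0$. It is at most $\log4$ on $S^1$, and at most $\log\mathrm{diam}\,f(I)$ on $I$.

The next estimate is a standard consequence of Teichmüller's extremal ring theorem (see Lemma 7.38 of [Vu]).

**(1.2.2) Proposition.** *Let $E,F\subset\mathbb C$ be nondegenerate continua. Let $U$ be continuous, with gradient in $L^2$, and suppose that $U\ge2/3$ on $E$ and $U\le1/3$ on $F$. Set $m=\mathrm{dist}(E,F)/\min(\mathrm{diam}\,E,\mathrm{diam}\,F)$. Then, for a universal $c_0>0$,*
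$$\int|\nabla U|^2\ge c_0\max\Big(\frac1{\log(2+m)},\ \log\frac1m\Big).$$

We also need the following theorem of Jones and Smirnov ([JS]).

**(1.2.3) Theorem.** *If the Riemann map of a simply connected domain in $\hat{\mathbb C}$ is Hölder continuous on $\bar\Delta$, then every homeomorphism of $\hat{\mathbb C}$ which is conformal off the boundary of the domain is a Möbius transformation.*

### §1.3. Cutoff functions on a tree.

Let $b$ be any nonconstant Hölder continuous function on $\mathbb T$, let $\tau$ be a maximum point, and define $d$ by (0.3). Set $e(t)=b(\tau)-b(\tau+t)$. For $0\le s\le t\le2\pi$,
$$d(\tau+s,\tau+t)=e(s)+e(t)-2\min_{[s,t]}e.\tag{1.3.1}$$
Hence $d$ is a pseudometric, and the quotient $\mathcal T$ is a compact real tree ([DL1], Theorem 2.1). In particular $\mathcal T$ is contractible. Note that $d(s,t)\le2[b]_\alpha|s-t|^\alpha$.

Fix $x\in\mathbb T$. We regard $\rho=d(x,\cdot)$ as a function on $[x,x+2\pi]$, vanishing at both ends, and we write $\rho(t,p)$ for its minimum between $t$ and $p$. Let $\gamma_r$ equal $1$ on $(-\infty,r]$, equal $0$ on $[2r,\infty)$, and be linear in between.

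Suppose that $4r\le\max\rho$. There are finitely many components of $\{\rho>2r\}$ on which $\rho$ reaches $4r$. Let $P$ consist of one point with $\rho\ge4r$ from each of them, and define
$$G_{x,r}(t)=\min_{p\in P}\gamma_r(\rho(t,p)).\tag{1.3.2}$$
This does not depend on the choice of $P$.

**(1.3.3) Lemma.** *The function $G=G_{x,r}$ equals $1$ on $\{\rho\le r\}$ and $0$ on $\{\rho\ge4r\}$. Moreover $Var(G)\le2|P|$ and $[G]_\alpha\le[\gamma_r\circ\rho]_\alpha$.*

*Proof of (1.3.3).* We have $\gamma_r\circ\rho\le G\le1$. A point with $\rho\ge4r$ lies in the same component of $\{\rho>2r\}$ as some $p\in P$, so $G$ vanishes there. Each function in (1.3.2) is monotone on either side of $p$, and has variation $2$.

Finally, $\gamma_r(\rho(t,p))$ is the maximum of $\gamma_r\circ\rho$ between $t$ and $p$. So on an arc not containing $x$, the oscillation of $G$ is at most that of $\gamma_r\circ\rho$. On an arc containing $x$ the same follows from $\gamma_r\circ\rho\le G\le1=\gamma_r(\rho(x))$. //

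**(1.3.4) Definition.** We say that $b$ is *admissible* if there is a constant $C$ such that, for all large $n$, there is a finite set $X_n\subset\mathbb T$ with the following properties.

(i) For every $s\in\mathbb T$ there is $x\in X_n$ with $d(x,s)\le2^{-2n-1}$.

(ii) For every $x\in X_n$, some finite convex combination $G$ of the functions $G_{x,r}$, $2^{-2n}\le r\le2^{-n}$, satisfies $\mathcal E(G)\le C/n$.

## §2. Degeneration of the Factorization.

This section is deterministic. Throughout, $\epsilon_j\to0$, and $b_j\to b$ uniformly on $\mathbb T$ with $\sup_j[b_j]_\alpha<\infty$ for some $\alpha\in(0,1)$. We let $\phi_j=e^{i\Phi_j}$ be any diffeomorphism for which $\Phi_j'$ is proportional to $\exp(b_j/\epsilon_j)$. We write $f_j,g_j,K_j,\lambda_j$ for the corresponding objects of §1.1. The aim is to prove the following.

**(2.0.1) Theorem.** *Suppose that $b$ is admissible. Then $f_j$ converges uniformly on $\bar\Delta$ to a map $f$ which depends only on $b$. This map is univalent in $\Delta$, is Hölder continuous up to the boundary, and maps $\bar\Delta$ onto $\hat{\mathbb C}$. For $s,t\in\mathbb T$, $f(s)=f(t)$ if and only if $d(s,t)=0$. Moreover $g_j(\infty)\to f(\tau)$ and $\lambda_j\to0$.*

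### §2.1. Laplace asymptotics.

We say that a sequence of functions on an interval converges *tamely* if it converges uniformly, with bounded $\alpha$-Hölder seminorms.

**(2.1.1) Lemma.** *Suppose that $\psi_j\to\psi$ tamely on a compact interval $J$, and that $p\in J$. Then $\epsilon_j\log\big|\int_p^te^{\psi_j/\epsilon_j}\big|$ converges to the maximum of $\psi$ between $p$ and $t$, tamely on compact subintervals of $J\setminus\{p\}$.*

*Proof of (2.1.1).* The function equals
$$\epsilon_j\log|t-p|+\epsilon_j\log\int_0^1\exp\big(\psi_j(p+v(t-p))/\epsilon_j\big)\,dv.$$
The first term tends to zero tamely away from $p$. The second has seminorm at most $[\psi_j]_\alpha$. It converges pointwise to the maximum, and hence uniformly. //

Fix $x$, and for the moment drop the index $j$ from $\Phi_j$ and $\epsilon_j$. The Möbius map
$$Y_j(\zeta)=-\frac{i\Phi'(x)}2\cdot\frac{\zeta+e^{i\Phi(x)}}{\zeta-e^{i\Phi(x)}}\tag{2.1.2}$$
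takes $\Delta^*$ onto the lower half-plane. Set
$$y_j(t)=Y_j(e^{i\Phi(t)})=-\frac{\Phi'(x)}2\cot\frac{\Phi(t)-\Phi(x)}2.\tag{2.1.3}$$
This is an increasing diffeomorphism of $(x,x+2\pi)$ onto $\mathbb R$.

**(2.1.4) Lemma.** *The functions $\rho_j=-\epsilon_j\log y_j'$ converge to $\rho=d(x,\cdot)$, tamely on compact subintervals of $(x,x+2\pi)$.*

*Proof of (2.1.4).* Let $Z_1(t)=\int_x^te^{b_j/\epsilon}$, $Z_2(t)=\int_t^{x+2\pi}e^{b_j/\epsilon}$ and $Z=Z_1+Z_2$. Define $S$ by
$$\sin\pi v=\pi v(1-v)S(v).\tag{2.1.5}$$
Then $S$ is smooth and positive on $[0,1]$. Since $\Phi(t)-\Phi(x)=2\pi Z_1/Z$,
$$y_j'(t)=\frac{\Phi'(x)\Phi'(t)}{4\sin^2(\pi Z_1/Z)}=e^{(b_j(x)+b_j(t))/\epsilon}\Big(\frac{Z}{Z_1Z_2\,S(Z_1/Z)}\Big)^2.\tag{2.1.6}$$
By (2.1.1), $\epsilon\log Z_1$ and $\epsilon\log Z_2$ converge tamely to the maxima of $b$ on the two arcs between $x$ and $t$. The constant $\epsilon\log Z$ converges to the larger of these maxima. The function $\log S(e^v)$ is bounded and Lipschitz for $v\le0$, so $\epsilon\log S(Z_1/Z)\to0$ tamely. Comparison with (0.3) completes the proof. //

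**(2.1.7) Remark.** On the line, this is the limit by which Matsumoto and Yor recover Pitman's $2M-X$ transform from exponential functionals ([MY]). A related appearance of the continuum random tree, for Brownian bridges in hyperbolic space, is in [CM].

### §2.2. Cutoff functions on the welded sphere.

**(2.2.1) Proposition.** *Fix $x$, and let $G$ be a finite convex combination of functions $G_{x,r}$. There are continuous functions $U_j$ on $\hat{\mathbb C}$, with gradients in $L^2$, such that*

*(a) $U_j\circ f_j\to G$ uniformly on $\mathbb T$;*

*(b) $\int|\nabla U_j|^2\to\mathcal E(G)$;*

*(c) $E_j=\{w\in K_j:U_j(w)\ge2/3\}$ is a nondegenerate continuum;*

*(d) if $d(x,\tau)<r$ for each $r$ occurring in $G$, then $g_j(\infty)\in E_j$ for large $j$.*

*Proof of (2.2.1).* For a single $G_{x,r}$, consider the function
$$w\mapsto\min_{p\in P}\gamma_r\big(-\epsilon_j\log|w-y_j(p)|\big)\tag{2.2.2}$$
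on the closed lower half-plane. It is Lipschitz, and it equals $1$ near $\infty$. In polar coordinates about $y_j(p)$, each function under the minimum has Dirichlet integral $\pi\epsilon_j\int(\gamma_r')^2=\pi\epsilon_j/r$. Thus the Dirichlet integral of (2.2.2) is at most $\pi|P|\epsilon_j/r$, which tends to zero.

Let $\Xi_j$ be the convex combination of the functions (2.2.2) which corresponds to $G$, and let $G_j=\Xi_j\circ y_j$. On $K_j$ we set $U_j=\Xi_j\circ Y_j\circ g_j^{-1}$. On $f_j(\Delta)$ we let $U_j\circ f_j$ be the harmonic extension of $G_j$. By (1.1.1), $U_j$ is continuous.

We claim that $G_j\to G$ tamely, with bounded variation. It suffices to prove this for the boundary values $\gamma_r\circ m_j$ of one function in (2.2.2), where
$$m_j(t)=-\epsilon_j\log|y_j(t)-y_j(p)|=-\epsilon_j\log\Big|\int_p^te^{-\rho_j/\epsilon_j}\Big|.$$
Choose compact intervals $J^-\subset(x,p)$ and $J^+\subset(p,x+2\pi)$ such that $\rho(\cdot,p)>2r$ at the endpoints nearer to $p$, and $\rho(\cdot,p)<r$ at the other two. By (2.1.4) and (2.1.1), $m_j\to\rho(\cdot,p)$ tamely on $J^\pm$. Now $m_j$ increases on $(x,p)$ and decreases on $(p,x+2\pi)$. So $\gamma_r\circ m_j$ has variation $2$, and for large $j$ it equals $0$ between $J^-$ and $J^+$ and $1$ beyond them. The same holds for $\gamma_r(\rho(\cdot,p))$. This proves the claim, and (a).

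By (1.1.5), $\mathcal E(G_j)\to\mathcal E(G)$. A quasicircle is removable for continuous functions with finite Dirichlet integral, so (b) follows from conformal invariance.

The function $\Xi_j$ does not decrease as one moves vertically away from the real axis. Hence every point of $\{\Xi_j\ge2/3\}$ is joined to $\infty$ within this set. This proves (c).

For (d), note that $|Y_j(\infty)-y_j(p)|\ge\Phi_j'(x)/2$, and that $\Phi_j'(x)\ge\exp((b_j(x)-\max b_j)/\epsilon_j)$. Therefore
$$-\epsilon_j\log|Y_j(\infty)-y_j(p)|\le b(\tau)-b(x)+o(1)=d(x,\tau)+o(1).$$
So $U_j(g_j(\infty))=1$ for large $j$. //

### §2.3. Convergence.

*Proof of (2.0.1).* We first prove equicontinuity. Since $d$ is a continuous nonzero pseudometric, there is $\delta>0$ with the following property: for each $x$ there is an arc $I$ of length $\delta$ on which $d(x,\cdot)\ge\delta$.

Let $n$ be large, let $x\in X_n$, and let $G$ be as in (ii) of (1.3.4). Then $G=0$ on $I$. For large $j$ we may apply (1.2.2) to $U_j$, $E_j$ and $F_j=f_j(I)$, with $\int|\nabla U_j|^2\le2C/n$. Since $\mathrm{dist}(E_j,F_j)\le4$, we obtain
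$$\min(\mathrm{diam}\,E_j,\mathrm{diam}\,F_j)\le4\big(e^{c_0n/2C}-2\big)^{-1}.$$
By (1.2.1), $\mathrm{diam}\,F_j$ is bounded below in terms of $\delta$. Hence there are $\kappa>0$ and $n_0$ such that $\mathrm{diam}\,E_j\le e^{-\kappa n}$ for $n\ge n_0$, $x\in X_n$ and $j\ge j(n)$.

Suppose that $d(s,t)\le2^{-2n-1}$, and choose $x\in X_n$ with $d(x,s)\le2^{-2n-1}$. Then $G(s)=G(t)=1$. Since $X_n$ is finite, (a) of (2.2.1) shows that, after enlarging $j(n)$,
$$d(s,t)\le2^{-2n-1}\ \Longrightarrow\ |f_j(s)-f_j(t)|\le e^{-\kappa n},\qquad j\ge j(n).\tag{2.3.1}$$
Taking $s=\tau$ and using (d) of (2.2.1), we also obtain
$$|g_j(\infty)-f_j(\tau)|\to0.\tag{2.3.2}$$
By (1.1.2), $\lambda_j\to0$.

By (2.3.1) the $f_j$ are equicontinuous on $\mathbb T$. By the maximum principle for $f_j-1/z$, every subsequence has a further subsequence which converges uniformly on $\bar\Delta$. Let $f$ be such a limit. It is univalent in $\Delta$, and (2.3.1) gives
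$$|f(s)-f(t)|\le C'd(s,t)^{\kappa/\log4}.\tag{2.3.3}$$
Thus $f$ is Hölder continuous on $\mathbb T$, and therefore on $\bar\Delta$ in the spherical metric. Also $f|_{\mathbb T}$ factors through $\mathcal T$.

Next we show that $f$ makes no other identifications. Suppose that $d(x,t)>4r>0$. Then $G_{x,r}$ equals $1$ on an arc $I$ about $x$, and $0$ on an arc $I'$ about $t$. By (1.2.1) the diameters of $f_j(I)$ and $f_j(I')$ are bounded below. By (2.2.1) and the second bound in (1.2.2), so is the distance between them. Hence $f(x)\ne f(t)$.

If a point $w$ were omitted by $f$ on $\bar\Delta$, then $f-w$ would have one pole and no zeros. The loop $f|_{\mathbb T}$ would then have winding number $-1$ about $w$. This is impossible, because the loop factors through the contractible space $\mathcal T$. So $f(\bar\Delta)=\hat{\mathbb C}$.

Finally, let $\tilde f$ be a second subsequential limit. The maps $f,\tilde f:\bar\Delta\to\hat{\mathbb C}$ are quotient maps with the same fibres. Hence $\tilde f=\chi\circ f$ for a homeomorphism $\chi$ of $\hat{\mathbb C}$. This homeomorphism is conformal on $f(\Delta)$, which is the complement of $\partial f(\Delta)$. By (1.2.3) it is a Möbius transformation. Since $f$ and $\tilde f$ both have the form $1/z+O(z)$, it is the identity.

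Thus the whole sequence converges. The same argument shows that the limit is determined by $d$. //

**(2.3.4) Remark.** Because $b_j$ is allowed to vary, the limit is insensitive to the regularization. For example, in (0.2) one may replace $b$ by a mollification or a polygonal interpolation, at any scale which tends to zero with $\beta$. Part (a) of (0.4) is unchanged.

## §3. The measures $\nu_\beta$ as $\beta\downarrow0$.

We now take $b$ to be the Brownian bridge. We first show that it is admissible, which disposes of the factors $u$ and $diag$. We then treat $l$, which in the limit depends only on $b$ at scale $\beta$ around its maximum.

### §3.1. Preliminaries on Brownian excursions.

We use three known facts.

(3.1.1) The function $e$ in (1.3.1) is a Brownian excursion of length $2\pi$ ([Ve]).

(3.1.2) For each fixed $s$, the process $t\mapsto d(\tau+s,\tau+s+t)$ is again a Brownian excursion of length $2\pi$. This is re-rooting invariance ([DL2], Theorem 2.2).

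(3.1.3) The excursion has the law of $|B|$, where $B$ is a Brownian bridge in $\mathbb R^3$ ([RY], Chapter XII).

Let $R=|W|$, where $W$ is a Brownian motion in $\mathbb R^3$ started at $0$. By the *halves* of a function $\rho$ on $[0,2\pi]$ we mean $\rho(t)$ and $\rho(2\pi-t)$, $0\le t\le\pi$. By (3.1.3) and the formula for the heat kernel, we have the following.

(3.1.4) The law of each half of the excursion has density at most $2^{3/2}$ with respect to the law of $R|_{[0,\pi]}$.

### §3.2. The Brownian bridge is admissible.

For a nonnegative continuous path $\rho$ on an interval, set
$$Q_r(\rho)=r^{-2}\,|\{\rho<4r\}|+\#\{\text{upcrossings of }[2r,4r]\}+r^{1/2}[\gamma_r\circ\rho]_{1/4}.$$
This can only increase when the path is extended.

**(3.2.1) Lemma.** *There is a constant $C$ such that, for $R$ on $[0,\infty)$ and all $n\ge1$,*
$$Prob\Big\{\sum_{k=n}^{2n}Q_{2^{-k}}(R)>Cn\Big\}\le2\cdot2^{-7n}.$$

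*Proof of (3.2.1).* Let $a=2^{-2n-1}$, and call $a,2a,4a,\dots$ the levels. Let $T_0=0$, and let $T_1$ be the hitting time of $a$. For $i\ge1$ let $T_{i+1}$ be the first time after $T_i$ at which $R$ is at a level other than $R(T_i)$. Set $r_0=a$, $r_i=R(T_i)$ for $i\ge1$, and $J_i=[T_i,T_{i+1}]$. On $J_i$ we have $R\le2r_i$, and also $R\ge r_i/2$ unless $r_i=a$. Define
$$\xi_i=1+r_i^{-2}|J_i|+r_i^{-1/2}[R|_{J_i}]_{1/4}.$$

Let $r=2^{-k}$, $n\le k\le2n$. The set $\{R<4r\}$ is covered by the $J_i$ with $r_i\le4r$. Each upcrossing of $[2r,4r]$ is completed at the end of some $J_i$ with $r_i=2r$. The function $\gamma_r\circ R$ is constant on $J_i$ unless $r_i\in\{r,2r\}$. Hence $Q_r(R)\le C\sum_{r_i\le4r}(r_i/r)^2\xi_i$. Summing over $k$,
$$\sum_{k=n}^{2n}Q_{2^{-k}}(R)\le C\sum_{i:\ r_i\le2^{2-n}}\xi_i.\tag{3.2.2}$$

The scale function of $R$ is $-1/x$. So for $i\ge1$, given the past, $r_{i+1}=2r_i$ with probability at least $2/3$, and otherwise $r_{i+1}=r_i/2$. It follows that $E\,r_{i+1}^{-1/2}\le q\,E\,r_i^{-1/2}$, where $q=2\sqrt2/3<1$. Therefore
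$$Prob\{r_i\le2^{2-n}\}\le q^{i-1}2^{(n+3)/2}.$$
So there is an integer $C_1$ such that, outside an event of probability $2^{-7n}$, only indices $i<C_1n$ occur in (3.2.2).

The variable $\xi_i$ is at most the same expression formed from $W(T_i+\cdot)-W(T_i)$, run until it leaves the ball of radius $4r_i$. By scaling and the strong Markov property, the conditional law of this bound, given the past at $T_i$, does not depend on the past, on $i$, or on $n$. This law has an exponential tail. Indeed the exit time has one, and $Prob\{[W|_{[0,t]}]_{1/4}>t\}\le Ce^{-t^{3/2}/C}$ by Fernique's theorem.

Thus there is $\theta>0$ with $E\exp(\theta\sum_{i<N}\xi_i)\le e^N$ for all $N$. Chebyshev's inequality with $N=C_1n$ completes the proof. //

**(3.2.3) Proposition.** *The Brownian bridge is almost surely admissible.*

*Proof of (3.2.3).* Let $X_n$ consist of $2^{6n}$ equally spaced points, starting at $\tau$. Since $[b]_{2/5}<\infty$, condition (i) of (1.3.4) holds for large $n$.

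For $x\in X_n$ let $q_k$ be the sum of $Q_{2^{-k}}$ over the two halves of $d(x,x+\cdot)$. Combine (3.1.2), (3.1.4), (3.2.1) and the Borel–Cantelli lemma. Almost surely, for all large $n$ and all $x\in X_n$, we have $\sum_{k=n}^{2n}q_k\le2Cn$. So there is a set $\Lambda$ of at least $n/2$ indices $k\in[n,2n]$ for which $q_k\le M$, where $M=4C+1$.

Let $k\in\Lambda$, $r=2^{-k}$ and $G_k=G_{x,r}$. Each point of $P$ accounts for a separate upcrossing of $[2r,4r]$ in one of the halves. So (1.3.3) gives
$$Var(G_k)\le2M,\qquad[G_k]_{1/4}\le Mr^{-1/2},\qquad|\{G_k\ne0\}|\le Mr^2.$$
The first two bounds and (1.1.4) give $\Omega_{G_k}(\eta)\le2M^2\eta(\eta/r^2)^{1/4}$. The third gives $\Omega_{G_k}(\eta)\le2Mr^2$. Thus
$$\Omega_{G_k}(\eta)^{1/2}\le2M\eta^{1/2}\,\psi(4^k\eta),\qquad\psi(v)=\min(v^{1/8},v^{-1/2}).$$
The sums $\sum_{k\in\mathbb Z}\psi(4^k\eta)$ are bounded, and $\int_0^\infty\psi(v)\,dv/v<\infty$. Let $G$ be the average of the $G_k$, $k\in\Lambda$. By (1.1.3) and Minkowski's inequality,
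$$\mathcal E(G)\le\frac{C}{|\Lambda|^2}\int_0^\infty\Big(\sum_{k\in\Lambda}\psi(4^k\eta)\Big)^2\frac{d\eta}\eta\le\frac{C'}{|\Lambda|}\le\frac{2C'}n.$$
This is (ii) of (1.3.4). //

*Proof of (a) of (0.4).* Apply (2.0.1) with $b_j=b$ and $\epsilon_j=\sqrt{\beta_j}$, where $\beta_j\to0$ is arbitrary. By (1.1.2), $u_\beta$ converges to $u_*=1/(f-f(\tau))$, which has the stated properties. //

### §3.3. The factor $l$.

Now let $R=|W|$ be two-sided, defined on $\mathbb R$. Since $E\,e^{-R(s)}=O(|s|^{-3/2})$, we can define
$$\Psi(s)=2\pi\int_{-\infty}^se^{-R}\Big/\int_{\mathbb R}e^{-R}.\tag{3.3.1}$$
Glue the closed upper half-plane to $\bar\Delta^*\setminus\{1\}$ by $s\mapsto e^{i\Psi(s)}$. The gluing is locally bi-Lipschitz, so the result is a Riemann surface $\Sigma(R)$. It is homeomorphic to a plane.

**(3.3.2) Lemma.** *Almost surely $\Sigma(R)$ is conformally equivalent to $\mathbb C$.*

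*Proof of (3.3.2).* Let $C_A\subset\Sigma(R)$ be the union of the closed half-disk of radius $A$ and the set $\{\zeta\in\bar\Delta^*:|\zeta-1|\ge1/A\}$. Let $cap_A(R)$ be the infimum of the Dirichlet integrals of compactly supported functions equal to $1$ on $C_A$. If $\Sigma(R)$ were a disk, $cap_A(R)$ would increase to infinity with $A$. We show that it stays bounded.

The process $R^\epsilon(s)=R(\epsilon^2s)/\epsilon$ has the same law as $R$. After the half-plane is scaled by $\epsilon^2$, the gluing map of $\Sigma(R^\epsilon)$ is given by (3.3.1) with $R/\epsilon$ in place of $R$. Call this map $\Psi^\epsilon$. On $\Delta^*$ take the function $\gamma_1(-\epsilon\log|\zeta-1|)$. Its Dirichlet integral is at most $2\pi\epsilon$. By (2.1.5) its boundary values are $\gamma_1\circ m_\epsilon$, where
$$m_\epsilon=-\epsilon\log|e^{i\Psi^\epsilon}-1|=-\epsilon\log\big(2\pi S(Z_1/Z)Z_1Z_2/Z^2\big).$$
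Here $Z_1=\int_{-\infty}^se^{-R/\epsilon}$, $Z_2=\int_s^\infty e^{-R/\epsilon}$ and $Z=Z_1+Z_2$.

For $s<a$, the increments of $\log Z_2$ are dominated by those of $\log\int_s^ae^{-R/\epsilon}$, and similarly for $Z_1$. So, as in (2.1.4), $m_\epsilon$ converges tamely on compact intervals to
$$\inf_{(-\infty,s]}R+\inf_{[s,\infty)}R.$$
This limit vanishes at $0$ and tends to infinity with $|s|$. Also $m_\epsilon$ first decreases and then increases. Hence, for small $\epsilon$, the function $\gamma_1\circ m_\epsilon$ has variation $2$ and bounded Hölder seminorm, is supported in a fixed interval, and equals $1$ on a fixed interval about $0$.

Extend this function to the point $s+iy$ by averaging over $[s-y,s+y]$ and multiplying by a fixed cutoff in $y$. The gradient of the average is at most $C/y$ times the oscillation on $[s-y,s+y]$. As in (1.1.4), the Dirichlet integral of the extension is therefore bounded.

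We conclude that there is a finite random variable $M$ such that, for every $A$, $cap_A(R^\epsilon)\le M$ for all small $\epsilon$. Since $R^\epsilon$ has the law of $R$, it follows that $Prob\{cap_A(R)>t\}\le Prob\{M>t\}$ for all $A$ and $t$. So $\sup_Acap_A(R)<\infty$ almost surely. //

By (3.3.2) there is a unique conformal isomorphism $\Sigma(R)\to\hat{\mathbb C}\setminus\{0\}$ whose restriction $L$ to $\Delta^*$ has the form $\zeta+O(1)$. Let $\omega\in S^1$ be uniform and independent of $R$. We define $\mu^-$ to be the law of the factor $l$ given by
$$l^{-1}(\zeta)=\omega L(\zeta/\omega).\tag{3.3.3}$$

*Proof of (b) of (0.4).* For $|s|\le\pi/\beta$ let $R_\beta(s)=(b(\tau)-b(\tau+\beta s))/\sqrt\beta$. Define $\Psi_\beta$ from $R_\beta$ as in (3.3.1), with the integrals restricted to $|s|\le\pi/\beta$. Then
$$\phi_\beta(e^{i(\tau+\beta s)})=\omega_\beta\,e^{i\Psi_\beta(s)},$$
where $\omega_\beta$ is uniform and independent of $b$. We claim that
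$$(\Psi_\beta,u_*)\to(\Psi,u_*)\ \text{ in law, with $\Psi$ independent of $u_*$,}\tag{3.3.4}$$
for the topology of local $C^1$ convergence of $\Psi_\beta$.

To see this, write $e=|B|$ as in (3.1.3), and extend $B$ periodically. The Gaussian process $B(\beta s)/\sqrt\beta$ converges in law to $W$, and its covariance with any fixed $B(t)$ is $O(\sqrt\beta)$. It is therefore asymptotically independent of the finite-dimensional marginals of $B$. By approximation in $L^1$ and conditioning on $B$, it is asymptotically independent of every fixed random variable. By (3.1.4), $E\int_{|s|>A}e^{-R_\beta}\to0$ as $A\to\infty$, uniformly in $\beta$. This proves (3.3.4).

By Skorokhod's representation and part (a), it remains to prove a deterministic statement. Suppose that $\Psi_\beta\to\Psi$ locally in $C^1$, and that $\Sigma(R)\cong\mathbb C$. Let $L_\beta$ be the map $l^{-1}$ belonging to $\omega_\beta^{-1}\phi_\beta$. We must show that $L_\beta\to L$.

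On the strip $|Re\,w|<\pi/\beta$ define
$$V_\beta(s+iy)=\begin{cases}\omega_\beta^{-1}\lambda_\beta\,u_\beta(e^{i(\tau+\beta(s+iy))}),&y\ge0,\\ L_\beta(e^{-y+i\Psi_\beta(s)}),&y\le0.\end{cases}$$
This is a locally quasiconformal embedding which omits $0$. By Koebe's theorem, $|V_\beta|\le4$ for $y\ge0$, and the $L_\beta$ form a normal family. The Beltrami coefficient of $V_\beta$ vanishes for $y>0$, and for $y<0$ it is a function of $\Psi_\beta'(s)$ alone. So the dilatations are locally bounded, and the Beltrami coefficients converge almost everywhere.

By the compactness theorem for quasiconformal maps ([AIM]), along a subsequence $L_\beta$ and $V_\beta$ converge locally uniformly. The limit of $V_\beta$ is nonconstant. It is therefore an embedding which omits $0$ and has the limiting Beltrami coefficient. The two limits fit together to form a holomorphic map $\Sigma(R)\to\hat{\mathbb C}\setminus\{0\}$.

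This map has the form $\zeta+O(1)$ at $\infty\in\Delta^*$, and it is bounded away from that point. Since $\Sigma(R)\cong\mathbb C$, it extends to a map of spheres of degree one, which must send the puncture to $0$. So its restriction to $\Delta^*$ is $L$. //

**(3.3.5) Remarks.** (a) In (0.2) the uniform rotation is on the left, as in [BLW]; this makes $\nu_\beta$ biinvariant under rotations. The coordinates in §3.2 of [Pi2] put the rotation on the right. With that reading the law of $(|\lambda_\beta|,u_\beta)$ is unchanged and $\omega_\beta\to1$. So (0.4) holds with $\omega=1$ in (3.3.3).

(b) Set
$$H(\phi)=\frac\beta2\int_0^{2\pi}\Phi'(t)^2dt.\tag{3.3.6}$$
The measures $e^{aH}\nu_\beta$, $a<1$, are the Virasoro orbital measures of [BLW]. By Theorem 3 of [BLW], their mass is $e^{\pi a\beta}\pi\sqrt a/\sin(\pi\sqrt a)$. Hence for each $a<1$ the densities are uniformly integrable as $\beta\downarrow0$. Also $H(\phi_\beta)=\frac12\int(\Psi_\beta')^2$ converges to $\frac12\int(\Psi')^2$, jointly with (3.3.4). It follows that for each of these measures, once normalized, the law of $u$ converges to the same $\mu^+$.

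## §4. On Invariance and the Diagonal Distribution.

It remains to describe how the limit behaves under translation, and how fast $diag$ tends to zero.

### §4.1. The right action.

Right translation extends to all normalized univalent functions in the following way. Extend the diffeomorphism $\sigma$ radially to $\bar\Delta$. Let $\chi$ be a quasiconformal map of $\hat{\mathbb C}$ fixing $0$ and $\infty$, whose Beltrami coefficient is that of $(u\circ\sigma)^{-1}$ on $u(\Delta)$, and is zero elsewhere. Define $u\cdot\sigma$ to be $\chi\circ u\circ\sigma$, scaled to have derivative $1$ at $0$.

If $u$ is the factor of $\phi$, then $u\cdot\sigma$ is the factor of $\phi\circ\sigma$. The map $u_*\cdot\sigma$ identifies $s$ and $t$ exactly when $d(\sigma(s),\sigma(t))=0$.

*Proof of (c) of (0.4).* Let $I$ be a proper closed arc, with an interior point $q$. Given a map which is continuous on $\bar\Delta$, let $\mathcal Y^+$ be the set of points of $I$ to the right of $q$ which it identifies with some point of $I$ to the left of $q$. Define $\mathcal Y^-$ symmetrically. Let $N^\pm(\eta)$ be the number of gaps of $\mathcal Y^\pm$ of length greater than $\eta$. We call $(I,q)$ *balanced* if $N^+(\eta)/N^-(\eta)\to1$ as $\eta\downarrow0$.

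Consider $u_*$, and suppose that $\tau\notin I$. Points $s<q<t$ of $I$ are identified exactly when $b(s)=b(t)=\max_{[s,t]}b$. Let $s^\pm(v)$ be the first points to the right and left of $q$ at which $b=b(q)+v$. Let $a>0$ be the largest $v$ for which both lie in $I$. The gaps of $\mathcal Y^\pm$ are then the jumps of $s^\pm$ on $[0,a]$.

For Brownian motion, these jumps form a Poisson process with Lévy measure $(2\pi t^3)^{-1/2}dt$. So almost surely, for all $v$, the number of jumps on $[0,v]$ which exceed $\eta$ is asymptotic to $v\sqrt{2/\pi\eta}$. By absolute continuity the same holds for $b$ on $I$. Hence $(I,q)$ is almost surely balanced for $u_*$, unless $\tau\in I$.

Now apply this to $(\sigma(I),\sigma(q))$, and suppose that $\tau\notin\sigma(I)$. Splitting $[0,a]$ into short intervals, we find that the counts for $u_*\cdot\sigma$ at $(I,q)$ satisfy
$$\sqrt{\pi\eta/2}\;N^\pm(\eta)\to\int_0^a\big((\sigma^{-1})'(s^\pm(v))\big)^{1/2}dv.$$
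If $\sigma'$ is strictly monotone on $I$, the two limits differ.

Since $\sigma$ is $C^2$ and is not a rotation, we can fix three disjoint arcs on which $\sigma'$ is strictly monotone, each with an interior point. Almost surely at least two of them are balanced for $u_*$, and at most one is balanced for $u_*\cdot\sigma$. So the two laws are mutually singular. //

### §4.2. The diagonal distribution.

We will see that $|\lambda|$ is comparable to $\beta|f'|$, evaluated at distance $\beta$ from $e^{i\tau}$. Makarov's estimate controls $f'$ near a typical boundary point. We use the mass transport principle to show that $\tau$ behaves like a typical point.

Let $\Gamma=PSU(1,1)$, with biinvariant Haar measure $dM$, and let $H$ be as in (3.3.6). The measure $e^H\nu_\beta$ is invariant under left translation by $\Gamma$ ([BLW], Theorems 1 and 4; compare (3.2.12) of [Pi2]). Set $N(\phi)=\int_\Gamma e^{-H(M\phi)}dM$. For $F\ge0$, invariance and Fubini's theorem give
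$$\int FN\,d\nu_\beta=\iint F(M\phi)e^{-H(M\phi)}\,dM\,d\nu_\beta\le\iint F(M\phi)\,dM\,d\nu_\beta.\tag{4.2.1}$$
By a *grid point* we mean a point of $\beta\mathbb Z\cap[0,2\pi)$. A grid point $\theta$ is *$A$-regular* for $\phi$ if $1/A\le\beta\Phi'\le A$ on $[\theta-2\beta,\theta+2\beta]$.

**(4.2.2) Lemma.** *For each $\eta>0$ there is $c_1>0$ such that $\nu_\beta\{N\ge c_1/\beta\}\ge1-2\eta$ for small $\beta$.*

*Proof of (4.2.2).* For a grid point $\theta$, let $y$ be as in (2.1.3), with $x=\theta$. Choose $M_\theta\in\Gamma$ so that $M_\theta\phi=e^{i\Theta}$, where $-\cot(\Theta/2)=\beta y$. Then
$$\beta\Theta'=\frac{2\beta^2y'}{1+\beta^2y^2}.$$
We claim that there is $A$ such that, for small $\beta$, with probability at least $1-\eta$,
$$\theta\text{ is $A$-regular for }M_\theta\phi,\quad\text{and}\quad H(M_\theta\phi)\le A.\tag{4.2.3}$$

Since $b$ has stationary increments on $\mathbb T$, we may take $\theta=0$. Let $w(s)=b(\beta s)/\sqrt\beta$ and $a(s)=\int_0^se^w$. Then $\Phi(\beta s)-\Phi(0)=\beta\Phi'(0)a(s)$, and $\beta\Phi'(0)\to0$. So, in probability and uniformly for $|s|\le2$,
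$$\beta\Theta'(\beta s)=(1+o(1))\frac{2e^{w(s)}}{1+a(s)^2}.$$
This gives the first part of (4.2.3). It also bounds the contribution of $|s|\le1$ to $H(M_0\phi)=\frac12\int(\beta\Theta'(\beta s))^2ds$.

For the remaining $s$ we use (2.1.6), which gives
$$\beta\Theta'\le2\beta^2y'\le C\beta^2e^{w}(Z_1^{-2}+Z_2^{-2}),\qquad Z_1=\beta a.$$
By time reversal, it suffices to show that $\int_1^{2\pi/\beta}e^{2w}a^{-4}ds$ is tight.

On $[0,\pi/\beta]$ the law of $w$ has bounded density with respect to Wiener measure. For Brownian motion, $\log a(s)\ge\max_{[0,s]}w-O(\log s)$, and the maximum eventually exceeds $s^{1/3}$. So the integral over $[1,\infty)$ is almost surely finite. For $t=\beta s\in[\pi,2\pi]$, (2.1.1) shows that $\sqrt\beta\log(e^wa^{-2})$ converges uniformly to
$$b(t)-2\max_{[0,t]}b\le-\max_{[0,\pi]}b<0.$$
So this part of the integral tends to zero. This proves the claim.

By Markov's inequality, with probability at least $1-2\eta$, (4.2.3) holds for at least half of the grid points. Let $\Gamma_0=\{M:1/2\le|M'|\le2\text{ on }S^1\}$. If (4.2.3) holds and $M\in\Gamma_0M_\theta$, then $H(M\phi)\le4A$, and $\theta$ is $2A$-regular for $M\phi$. A diffeomorphism has at most $CA$ grid points which are $2A$-regular, because its total increase is $2\pi$. So the sets $\Gamma_0M_\theta$ have overlap at most $CA$, and
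$$N\ge\frac\pi\beta\cdot\frac{e^{-4A}\,vol(\Gamma_0)}{CA}.\quad//$$

**(4.2.4) Lemma.** *If $\theta$ is $A$-regular for $\phi$ and $|t-\theta|\le\beta$, then $|\lambda|$ is comparable to $\beta|f'(e^{-\beta+it})|$, with constants depending only on $A$.*

*Proof of (4.2.4).* On the square $|s|,|y|<2$ consider the map which equals $f(e^{i(\theta+\beta(s+iy))})$ for $y\ge0$, and $g(e^{-y+i\Phi(\theta+\beta s)})$ for $y\le0$. It is an $A$-quasiconformal embedding into $\mathbb C$. Hence it is quasisymmetric on $|s|,|y|\le3/2$, with control depending only on $A$ ([AIM]).

For $|s|\le1$, the distance between the images of $s+i$ and $s+3i/2$ is therefore comparable to the distance between the images of $-i$ and $-3i/2$. By Koebe's distortion theorem, the first distance is comparable to $\beta|f'(e^{-\beta+i(\theta+\beta s)})|$. Since $g=g(\infty)+\lambda/\zeta+\cdots$, the second is comparable to $|\lambda|$. //

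*Proof of (d) of (0.4).* The function $\log(-z^2f')$ vanishes at $0$ and has universally bounded Bloch norm. Makarov's integral means estimate ([Po], Theorem 8.9) gives, for small $\beta$,
$$\int_{\mathbb T}\big(\log|f'(e^{-\beta+it})|\big)^2dt\le C\log(1/\beta).$$
So for $k>0$ the set
$$\mathcal B=\big\{t:\ \big|\log|f'(e^{-\beta+it})|\big|>k\sqrt{\log(1/\beta)}\big\}$$
has measure at most $C/k^2$. Like $f$, it is the same for all $M\phi$, $M\in\Gamma$.

Let $F$ be the indicator of the event that $\phi$ has an $A$-regular grid point and $|\log(|\lambda|/\beta)|>2k\sqrt{\log(1/\beta)}$. Suppose that $\beta$ is small and $F(M\phi)=1$. By (4.2.4), $M\phi$ has an $A$-regular grid point $\theta$ with $[\theta-\beta,\theta+\beta]\subset\mathcal B$. At most $C/(k^2\beta)$ grid points satisfy this inclusion.

If $\theta$ is $A$-regular for both $M\phi$ and $M_1\phi$, then $MM_1^{-1}$ has derivative at least $A^{-2}$ on an arc of length $4/A$. This confines $MM_1^{-1}$ to a compact set depending only on $A$. Hence $\int F(M\phi)\,dM\le C_A/(k^2\beta)$. By (4.2.1) and (4.2.2),
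$$\nu_\beta\{F=1\}\le2\eta+\frac{C_A}{c_1k^2}.$$

By (3.3.4) we can choose $A$ so that, for small $\beta$, the grid point nearest to $\tau$ is $A$-regular with probability at least $1-\eta$. We then choose $k$ so that the last term above is at most $\eta$. For small $\beta$ this gives
$$\nu_\beta\big\{|\log(|\lambda|/\beta)|>2k\sqrt{\log(1/\beta)}\big\}\le4\eta.\quad//$$
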